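\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rank}{rank}

\title[Nearly Ramanujan double covers of hyperbolic surfaces]{On the magneto-spectral height and nearly Ramanujan double covers of hyperbolic surfaces}
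\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue, for hyperbolic surfaces, of the theorem of Marcus, Spielman and Srivastava on $2$-lifts of graphs. For every $\eps>0$, a hyperbolic surface of finite area has a double cover with no new spectrum below $1/4-\eps$, unless it contains a pair of pants whose boundary length is bounded in terms of $\eps$. Nothing is assumed about the genus or the spectral gap of the surface. The same holds for cyclic covers of any fixed degree, and there is a version in variable curvature. In particular, the magneto-spectral height of closed hyperbolic surfaces tends to $1/4$ as the injectivity radius tends to infinity. We also show that $\eps$ cannot be removed, however large the injectivity radius is. The main tool is a dimension-free existence theorem for local random operators, which we derive from the solution of the Kadison--Singer problem.
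\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper, we study how far the new spectrum of a double cover of a hyperbolic surface can be pushed away from zero. Let us first fix the notation.

Surfaces are connected, oriented and complete, unless stated otherwise. A \emph{character} of a surface $S$ is a homomorphism $\chi:\pi_1(S)\to S^1$. It determines a flat line bundle and a \emph{twisted Laplacian} $\Delta^\chi$, and we denote the bottom of the spectrum of $\Delta^\chi$ by $\lambda_1^\chi(S)$. The bottom of the $L^2$-spectrum of the universal cover is denoted by $\lambda_0(\widetilde S)$. It equals $1/4$ if $S$ is hyperbolic.

A character $\chi$ with values in the group $\mu_m$ of $m$-th roots of unity defines a cyclic cover of degree $m$. The Laplacian of this cover is the direct sum of the operators $\Delta^{\chi^j}$, $0\le j<m$, and the summands with $j\ne0$ give its \emph{new spectrum}. If $S$ has finite area and $0$ is not in the new spectrum, then the cover is connected.

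\begin{definition}
The \emph{magneto-spectral height} of $S$ and its cyclic versions are
$$ \nu(S)=\sup_\chi\lambda_1^\chi(S),\qquad
\nu^m(S)=\max_{\chi:\pi_1(S)\to\mu_m}\ \min_{1\le j<m}\lambda_1^{\chi^j}(S)\quad(m\ge2). $$
\end{definition}

Thus $\nu^m(S)\le\nu(S)$, and $\nu^2(S)$ is the best possible bottom of the new spectrum of a double cover. The invariant $\nu$ was introduced for graphs and compact manifolds by Hu, Hua, Kamtue, Liu, M\"unch and Peyerimhoff \cite{HHK25}, who also define $\nu^m$ for graphs.

By a theorem of Marcus, Spielman and Srivastava \cite{MSS1}, every finite $d$-regular graph has a $2$-lift whose new Laplace eigenvalues are at least $d-2\sqrt{d-1}$, the bottom of the spectrum of the universal cover. The corresponding statement for hyperbolic surfaces would be $\nu^2(S)\ge1/4$. It has been asked and conjectured several times (see \cite{HP26} for the history). The Small Eigenvalues Problem in \cite[Section 6]{HHK25} asks for the weaker inequality $\nu(S)\ge1/4$, and about the behaviour of $\nu(S)$ as the injectivity radius $\inj(S)$ tends to infinity.

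Hatcher and Petri \cite{HP26} recently found an obstruction. If $S$ contains a pair of pants with three very short null-homologous boundary curves, then every double cover has a new eigenvalue close to $0$. The same test function shows that $\nu(S)$ is close to $0$. Our main result states that, up to an arbitrarily small error, short pairs of pants are the only obstruction.

\begin{definition}
A hyperbolic surface of finite area is \emph{$L$-tangle-free} if every pair of pants, in every geodesic pants decomposition, has total boundary length larger than $L$. Cusps count as boundary curves of length $0$.
\end{definition}

This is a slight variant of a notion of Monk and Thomas \cite{MT22}. It holds if $\inj(S)>L/6$, but it also allows cusps and arbitrarily short closed geodesics.

\begin{theorem}\label{thm:main}
For every $m\ge2$ and $\eps>0$ there is $L>0$ such that every $L$-tangle-free hyperbolic surface $S$ of finite area satisfies
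$$ \nu^m(S)\ge\frac14-\eps. $$
In particular, for $m=2$, the surface has a double cover with no new spectrum below $1/4-\eps$.
\end{theorem}

The constant $L$ does not depend on the genus or on the spectral gap of $S$. We derive Theorem \ref{thm:main} from the following result in variable curvature.

\begin{theorem}\label{thm:variable}
For every $m\ge2$ and $\eps>0$ there are $R_0,c>0$ with the following property. If $S$ is a closed surface with Gaussian curvature in $[-1,0]$ and $\inj(S)\ge R_0$, then there is a character $\chi:\pi_1(S)\to\mu_m$ with
\begin{equation}\label{eq:good}
\min_{1\le j<m}\lambda_1^{\chi^j}(S)\ge\lambda_0(\widetilde S)-\eps.
\end{equation}
Moreover, the proportion of characters $\pi_1(S)\to\mu_m$ violating \eqref{eq:good} is at most $\area(S)\exp(-e^{c\inj(S)})$.
\end{theorem}

So almost all cyclic covers are nearly optimal once $\inj(S)$ exceeds a large multiple of $\log\log\area(S)$. For a fixed injectivity radius this is false: almost all double covers can have a new eigenvalue close to $0$ (Example \ref{ex:random}). The existence statement therefore concerns a rare event.

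\begin{corollary}\label{cor:main}
\begin{itemize}
\item[(a)] If $S_n$ are closed hyperbolic surfaces with $\inj(S_n)\to\infty$, then $\nu(S_n)\to1/4$, and $\nu^m(S_n)\to1/4$ for every $m\ge2$.
\item[(b)] For every $\eps\in(0,1/4)$ there is $L$ such that every $L$-tangle-free hyperbolic surface $S$ of finite area is the base of an infinite tower of connected double covers $\cdots\to S_2\to S_1\to S$ in which no new spectrum appears below $1/4-\eps$.
\end{itemize}
\end{corollary}

One might hope that the exact bound $1/4$ holds once short geodesics are excluded. This is not the case.

\begin{theorem}\label{thm:counter}
There are closed hyperbolic surfaces $S$ of arbitrarily large injectivity radius with $\nu(S)<1/4$.
\end{theorem}

Hence the error term in Theorems \ref{thm:main} and \ref{thm:variable} is necessary. Corollary \ref{cor:main}(a) and Theorem \ref{thm:counter} answer the two questions about $\nu$ in the Small Eigenvalues Problem of \cite{HHK25}.

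\subsection{Structure of the paper}

Section \ref{sec:examples} contains the proof of Theorem \ref{thm:counter} and the example in which random covers fail.

Section \ref{sec:general} does not involve surfaces. Its main result, Theorem \ref{thm:local}, concerns an operator on a graph of bounded degree which depends locally on independent random variables. Suppose that large Rayleigh quotients are produced neither by vectors supported in a ball nor by random vectors which depend locally on the variables. Then some outcome has no large eigenvalue at all.

In Section \ref{sec:inj}, we prove Theorem \ref{thm:variable}. A character cannot be chosen by independent local decisions, because it has to be flat. We therefore first allow the holonomy to be non-trivial around a sparse set of points, which we call vortices, and apply Theorem \ref{thm:local} (Proposition \ref{prop:vortices}). We then cancel the vortices against each other along a connected network which is too thin to carry a small eigenvalue (Proposition \ref{prop:network}).

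In Section \ref{sec:capping}, we cap off short geodesics and cusps to obtain Theorem \ref{thm:main} and Corollary \ref{cor:main}. Section \ref{sec:problems} lists some open problems.

\subsection{Context and outlook}

Towers of $2$-lifts were proposed as a source of optimal expanders by Bilu and Linial \cite{BL06}, and the result of \cite{MSS1} was extended to lifts of all degrees in \cite{HPS18}. The proofs in \cite{MSS1,HPS18} use that the edges can be twisted independently and that each twist is a perturbation of very small rank. Both facts fail on a surface.

For hyperbolic surfaces, covers with no new spectrum below $1/4-\eps$ were first found by Hide and Magee \cite{HM23}, for non-compact bases of finite area. Closed bases were treated by Magee, Puder and van Handel \cite{MPvH25}, with a polynomial rate in \cite{HMT25}. In these results the base is fixed and the degree tends to infinity. In ours the degree is fixed and the base is arbitrary within a geometric class. In degree two, Hatcher and Petri \cite{HP26} obtain the exact bound $1/4$ for all four-punctured spheres and for certain closed surfaces with a very short pants decomposition. To our knowledge, no bound approaching $1/4$ was known for surfaces of large injectivity radius, for any fixed degree or even for $\nu$. The probability estimate in Theorem \ref{thm:variable} is a counterpart of a result of Mohanty, O'Donnell and Paredes on random signings of graphs \cite{MOP20}.

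Several ideas in the proof come from elsewhere. The spectral projection onto the unwanted eigenvalues has very small matrix entries. It is thus a finite version of a ghost operator in coarse geometry \cite{Roe03}, and this makes the Kadison--Singer theorem \cite{MSS2} applicable. We combine this with IMS localization and the Birman--Schwinger principle. Replacing an averaged model gradually by actual values is a standard derandomization strategy; see \cite{WLZ26} for a recent matrix version. The use of the Kadison--Singer theorem to find thin connected subgraphs goes back to \cite{HO14,AOG14}, and the weights in Lemma \ref{lem:thin} are the maximum entropy weights of \cite{AGM17}. The capping in Section \ref{sec:capping} follows the compactification technique of Brooks \cite{Br99}.

\section{Examples of surfaces}\label{sec:examples}

In this section, $\ell>0$ is fixed. We construct closed surfaces without closed geodesics shorter than $\ell$ which contain a large piece on which all characters are trivial. By a \emph{crossing arc} in a surface with geodesic boundary we mean a geodesic arc with both endpoints on the boundary which is not contained in the boundary.

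\begin{lemma}\label{lem:cap}
There is a compact hyperbolic surface $C$, bounded by a single geodesic of some length $b\ge2\ell$, in which all closed geodesics and all crossing arcs have length at least $\ell$.
\end{lemma}

\begin{proof}
Take a one-holed torus whose boundary geodesic is so short that its collar has width at least $\ell$ (see \cite[Chapter 4]{Bu92}). A crossing arc has to leave the collar, so it has length at least $\ell$. There are finitely many closed geodesics of length less than $2\ell$, and free groups are residually finite $3$-groups. Hence there is a regular cover, of degree a power of $3$, without closed geodesics of length less than $2\ell$. It has an odd number of boundary components, all of the same length $b\ge2\ell$. We glue all but one of them in pairs. A closed geodesic or crossing arc of the resulting surface is either a closed geodesic of the cover or contains a crossing arc of the cover.
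\end{proof}

Let $P$ be the pair of pants with three boundary geodesics of length $b$. Let $Y$ be obtained by gluing finitely many copies of $P$ in the pattern of a tree, with arbitrary twists. Let $S_Y$ be the closed surface obtained by attaching a copy of $C$ to each boundary curve of $Y$.

\begin{lemma}\label{lem:tree}
We have $\inj(S_Y)\ge\ell/2$, and every character of $S_Y$ is trivial on $\pi_1(Y)$.
\end{lemma}

\begin{proof}
Every non-contractible loop in $P$ has length at least $b$. A crossing arc of $P$ with both endpoints on the same boundary curve can be closed up to a non-contractible loop by a boundary arc of length at most $b/2$. So it has length at least $b/2\ge\ell$.

A closed geodesic of $S_Y$ which lies in one of the pieces has length at least $\ell$. Any other closed geodesic follows a closed walk in the tree of pieces. It therefore enters and leaves some piece through the same curve, and again has length at least $\ell$.

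Since $Y$ has genus zero, its first homology is generated by its boundary curves. Each of them bounds a copy of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Glue two copies of $P$ along their boundaries to obtain a closed surface $\mathbb H^2/\Lambda$ of genus two. Its dual graph consists of two vertices joined by three edges. The universal cover of this graph gives a regular cover $Y_\infty=\mathbb H^2/\Lambda'$, which consists of copies of $P$ glued along the $3$-regular tree. Here $\Lambda'$ is a non-trivial normal subgroup of $\Lambda$.

By a theorem of Roblin \cite{Ro05} (see also \cite[Theorem 1.1]{Ja15}), the critical exponent of a non-trivial normal subgroup of a non-elementary group of divergence type is strictly larger than half the critical exponent of the group. As $\Lambda$ is cocompact, the critical exponent $\delta$ of $\Lambda'$ satisfies $\delta>1/2$. In this range, the bottom of the spectrum of $Y_\infty$ equals $\delta(1-\delta)$ by \cite{Su87}, and so it is less than $1/4$.

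Hence there is a compactly supported function $f$ on $Y_\infty$ with Rayleigh quotient less than $1/4$. Let $Y$ be a finite connected union of copies of $P$ containing its support. By Lemma \ref{lem:tree}, $f$ is a test function for every twisted Laplacian on $S_Y$. Thus $\nu(S_Y)<1/4$.
\end{proof}

\begin{example}[Random double covers can fail]\label{ex:random}
Let $Y$ be a chain of $n$ copies of $P$. A uniformly random character $\pi_1(S_Y)\to\mu_2$ has independent uniform restrictions to the copies of $C$. Fix $t$. With probability tending to $1$ as $n\to\infty$, there are $t$ consecutive copies of $P$ such that the character is trivial on all the attached copies of $C$. A function which equals $1$ on this stretch, and is cut off near its two ends, has Rayleigh quotient $O(1/t)$. So the smallest new eigenvalue of a random double cover tends to $0$ in probability, although $\inj(S_Y)\ge\ell/2$.
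\end{example}

\section{General results}\label{sec:general}

Inequalities between self-adjoint operators are meant in the sense of quadratic forms, and scalars stand for multiples of the identity.

\subsection{Consequences of the Kadison--Singer theorem}

We use the following extension of the main theorem of \cite{MSS2} to matrices of arbitrary rank. It is due to Cohen and, independently, to Br\"and\'en.

\begin{theorem}[see {\cite[Theorem 6.1]{Bra18}} or {\cite[Theorem 2.1]{Bo23}}]\label{thm:KS}
Let $X_i$ be finitely many independent positive semidefinite random matrices, each taking finitely many values, with $\sum_i\E X_i=1$ and $\E\tr X_i\le\kappa$. Then $\|\sum_iX_i\|\le(1+\sqrt\kappa)^2$ with positive probability.
\end{theorem}

\begin{lemma}\label{lem:twosided}
Let $Z_i$ be finitely many independent Hermitian random $r\times r$ matrices of mean zero, each taking finitely many values. Assume that $-M_i\le Z_i\le M_i$ for deterministic matrices $M_i$ with $\sum_iM_i\le1$ and $\tr M_i\le\kappa\le1$. Then $Z=\sum_iZ_i$ satisfies $\|Z\|\le5\sqrt\kappa$ with positive probability. Moreover,
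$$ \mathbb P(\|Z\|\ge t)\le2r\exp(-t^2/(8\kappa))\quad\text{for all $t>0$.} $$
\end{lemma}

\begin{proof}
The matrices $(M_i+Z_i)\oplus(M_i-Z_i)$ are positive semidefinite with trace at most $2\kappa$. We add deterministic positive semidefinite matrices of trace at most $2\kappa$ so that the total sum becomes $(1+Z)\oplus(1-Z)$. Theorem \ref{thm:KS} gives an outcome with $1+\|Z\|\le(1+\sqrt{2\kappa})^2\le1+5\sqrt\kappa$.

We can write $Z_i=M_i^{1/2}C_iM_i^{1/2}$ with $\|C_i\|\le1$, so $Z_i^2\le\kappa M_i$. The tail bound is now the matrix Hoeffding inequality \cite[Theorem 1.3]{Tr12}.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $k\ge81$ and let $H$ be a finite loopless $2k$-edge-connected multigraph with at least two vertices. For each edge $e$, let $M_e$ be a positive semidefinite matrix, with $\sum_eM_e\le1$ and $\tr M_e\le1/k$. Then $H$ has a connected spanning subgraph $H'$ with $\sum_{e\in H'}M_e\le18/\sqrt k$.
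\end{lemma}

\begin{proof}
By the theorem of Nash-Williams and Tutte, $H$ has $k$ edge-disjoint spanning trees. Let $x$ be the average of their indicator vectors, so that $x_e\le1/k$. The function
$$ \Phi(t)=\log\sum_{T}\exp\Big(\sum_{e\in T}t_e\Big)-\sum_ex_et_e, $$
where $T$ runs through all spanning trees, is smooth and non-negative. Hence there are points $t$ at which its gradient is arbitrarily small. So we find weights $w_e=e^{t_e}$ for which the weighted random spanning tree contains each edge with probability at most $2/k$.

Let $b_e$ be the signed incidence vector of $e$, and let $\Delta_w=\sum_ew_eb_eb_e^\top$, acting on the orthogonal complement of the constants. The matrices $N_e=w_e\Delta_w^{-1/2}b_eb_e^\top\Delta_w^{-1/2}$ sum to $1$. By Kirchhoff's formula \cite[Chapter 4]{LP16}, $\tr N_e$ is the probability that the random tree contains $e$.

Let $\xi_e\in\{0,1\}$ be independent with mean $p=9/\sqrt k$. We apply Lemma \ref{lem:twosided} to $Z_e=(\xi_e-p)(M_e\oplus N_e)$ with $\kappa=3/k$. Since $5\sqrt\kappa<p$, there is an outcome for which $\sum_e\xi_eM_e\le2p$ and $\sum_e\xi_eN_e$ is positive definite. The latter means that the edges with $\xi_e=1$ form a connected spanning subgraph.
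\end{proof}

\subsection{Local random operators}

Let $d\ge2$, and let $G$ be a finite graph with vertex set $V$ and vertex degrees at most $d$. Its balls $B_r(v)$ have at most $d^{r+1}$ vertices. Let $\HH=\bigoplus_{v\in V}\HH_v$ be an orthogonal sum of Hilbert spaces, possibly of infinite dimension. We write $\Pi_v$ for the projection onto $\HH_v$ and $\Pi_U=\sum_{v\in U}\Pi_v$. Functions on $V$ act on $\HH$ by multiplication. Let $\omega=(\omega_v)_{v\in V}$ be independent random variables, each uniformly distributed on a set with at most $d$ elements.

\begin{definition}
A random vector $f(\omega)\in\HH$ is \emph{$r$-local} if, for every $v$, the component $\Pi_vf$ depends only on the variables in $B_r(v)$. A random self-adjoint operator $A(\omega)$ is \emph{$r$-local} if, for every $v$, we have $\Pi_vA=\Pi_vA\Pi_{B_r(v)}$ and this operator depends only on the variables in $B_r(v)$.
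\end{definition}

\begin{theorem}\label{thm:local}
For all $d\ge2$ and $\eps\in(0,1)$ there are $n,R_0\in\mathbb N$ and $c>0$ with the following property. Let $A$ be a $1$-local random operator with $\|A\|\le1$ and with Hilbert--Schmidt norms $\|\Pi_vA\|_{\HS}\le d$, for all $v$ and $\omega$. Let $\theta\in[0,1]$, let $R\ge R_0$ be an integer, and assume that
\begin{itemize}
\item[(i)] $\|\Pi_{B_R(v)}A\Pi_{B_R(v)}\|\le\theta$ for all $v$ and $\omega$;
\item[(ii)] $\E\langle Af,f\rangle\le\theta\,\E\|f\|^2$ for all $n$-local random vectors $f$.
\end{itemize}
Then the probability that $A\le\theta+\eps$ is positive, and it is at least $1-|V|\exp(-e^{cR})$.
\end{theorem}

We need the following lemma. It says that local random operators can be replaced by their expectations, as long as they are tested against an operator with small local traces.

\begin{lemma}\label{lem:conc}
For all $d,n$ and $\beta>0$ there are $\kappa_0,C>0$ with the following property. Let $F_1,\dots,F_n$ be $n$-local random operators of norm at most $1$. Let $K$ be a deterministic operator of finite rank with $0\le K\le1$ and $\tr(\Pi_vK)\le\kappa\le\kappa_0$ for all $v$. Then the event
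$$ \|K^{1/2}(F_j-\E F_j)K^{1/2}\|\le\beta\quad\text{for $j=1,\dots,n$} $$
has positive probability, and it fails with probability at most $C\rank(K)e^{-1/(C\kappa)}$.
\end{lemma}

\begin{proof}
Partition $V$ into $q=d^{2n+1}$ sets $U_1,\dots,U_q$ such that distinct vertices in the same set have distance larger than $2n$. We reveal the variables in these sets one set after the other, and write $F_j-\E F_j=\sum_{l=1}^qD_{j,l}$ as a sum of martingale differences.

Fix $l$ and the variables in $U_1,\dots,U_{l-1}$. Then $D_{j,l}$ is an $n$-local function of the variables in $U_l$, with mean zero and norm at most $2$. The balls $B_n(w)$, $w\in U_l$, are disjoint. If $v\in B_n(w)$, then $\Pi_vD_{j,l}$ depends only on $\omega_w$. If $v$ lies in none of these balls, then $\Pi_vD_{j,l}=0$. It follows that
$$ D_{j,l}=\sum_{w\in U_l}D_{j,w},\qquad D_{j,w}=\E[D_{j,l}\mid\omega_w]=\Pi_{B_n(w)}D_{j,l}. $$
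The operator $D_{j,w}$ is self-adjoint, and so $\pm D_{j,w}\le2\Pi_{B_n(w)}$. We apply Lemma \ref{lem:twosided}, on $n$ copies of the range of $K$, to
$$ Z_w=\frac12\bigoplus_{j=1}^nK^{1/2}D_{j,w}K^{1/2},\qquad M_w=\bigoplus_{j=1}^nK^{1/2}\Pi_{B_n(w)}K^{1/2}. $$
Here $\sum_wM_w\le1$ and $\tr M_w\le nd^{n+1}\kappa$. If $\kappa_0$ is small, then $\|K^{1/2}D_{j,l}K^{1/2}\|\le\beta/q$ holds for all $j$ with positive probability, and the probability of failure is bounded as in the statement. Doing this for $l=1,\dots,q$ in turn proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\eta=\eps/3$, and choose $D\in\mathbb N$ with $2d/D^2\le\eta$. Partition $V$ into $N=d^{2D+2}$ sets $V_1,\dots,V_N$ such that distinct vertices in the same set have distance at least $2D+2$. Put
$$ \delta=\eta/N,\qquad\theta_i=\theta+2\eta+i\delta\quad(0\le i\le N). $$
Choose $n\ge1$ and a real polynomial $p$ of degree at most $n$ with
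\begin{equation}\label{eq:poly}
|p(x)-1/x|\le\delta/8\quad\text{for $x\in[\delta,4]$.}
\end{equation}
All these choices depend only on $d$ and $\eps$.

\medskip

{\bf Step 1: Partially averaged operators.}
Let $\LL_i$ be the space of $n$-local random vectors which depend only on the variables in $V_{i+1}\cup\dots\cup V_N$, with the inner product $\E\langle f,g\rangle$. It is an orthogonal sum over $v\in V$, whose summand at $v$ is the tensor product of $\HH_v$ with a space of dimension at most $d^{d^{n+1}}$. We denote the corresponding projections again by $\Pi_v$. Given values of the variables in $V_1\cup\dots\cup V_i$, let $A_i$ be the operator on $\LL_i$ defined by
$$ \langle A_if,g\rangle=\E\langle Af,g\rangle, $$
where the expectation is over the remaining variables. Then $A_N=A(\omega)$, and $A_0\le\theta\le\theta_0$ by (ii). As a function of the variables which have been fixed, $A_i$ is $1$-local. It has norm at most $1$, satisfies (i), and
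$$ \|\Pi_vA_i\|_{\HS}^2\le h:=d^2\cdot d^{d^{n+1}}. $$

Since $\theta_N=\theta+\eps$, the theorem follows from the next claim, after choosing $c$ small and $R_0$ large.

\medskip

{\bf Claim:} Fix values of the variables in $V_1\cup\dots\cup V_{i-1}$ for which $A_{i-1}\le\theta_{i-1}$. If $R$ is large, then $A_i\le\theta_i$ holds with positive probability over the variables in $V_i$. It fails with probability at most $C|V|\exp(-(1+\eta)^{2R}/C)$, where $C$ depends only on $d$ and $\eps$.

\medskip

To prove the claim, we may assume $V_i\ne\emptyset$. Let $\xi$ denote the variables in $V_i$, and write $X(\xi)=A_i$ and $\mathbf X=A_{i-1}$.

\medskip

{\bf Step 2: A correction which does not depend on $\xi$.}
Define functions on $V$ by
$$ u(v)=\frac\pi2\min\Big\{1,\frac{(\dist(v,V_i)-1)_+}{D}\Big\},\qquad\phi=\sin u,\qquad\psi=\cos u. $$
The operator $X-\phi X\phi-\psi X\psi$ has the blocks $(1-\cos(u(v)-u(w)))\Pi_vX\Pi_w$. They vanish unless $v$ and $w$ are adjacent, and they have norm at most $2/D^2$. Hence
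$$ X(\xi)\le\phi X(\xi)\phi+\psi X(\xi)\psi+\eta. $$
The function $\psi$ is supported in the balls $B_D(z)$, $z\in V_i$, which are pairwise disjoint and non-adjacent. So (i) gives $\psi X(\xi)\psi\le\theta\psi^2$ if $R\ge D$. The function $\phi$ vanishes within distance $1$ of $V_i$, so $\phi X(\xi)\phi$ does not depend on $\xi$. Fix any value $\xi^0$, and set
$$ X_0=X(\xi^0),\qquad K=\phi\,(X_0-\theta-\eta)_+\,\phi. $$
Then $0\le K\le1$ and $\phi X(\xi)\phi\le(\theta+\eta)\phi^2+K$. Therefore,
\begin{equation}\label{eq:corrected}
X(\xi)-K\le\theta+2\eta\le\theta_{i-1}\quad\text{for all $\xi$.}
\end{equation}

Since $\|X_0\|_{\HS}^2\le h|V|$, we have $\rank K\le h|V|/\eta^2$. The operator $X_0^R\Pi_v$ is obtained from $X_0\Pi_v$ by applying the compression of $X_0$ to $B_R(v)$ another $R-1$ times. Using (i) and the inequality $(x-\theta-\eta)_+\le(x/(\theta+\eta))^{2R}$ on $[-1,1]$, we obtain
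\begin{equation}\label{eq:trace}
\tr(\Pi_vK)\le\frac{\|X_0^R\Pi_v\|_{\HS}^2}{(\theta+\eta)^{2R}}\le\frac{h\,\theta^{2R-2}}{(\theta+\eta)^{2R}}\le\frac{h}{\eta^2(1+\eta)^{2R-2}}.
\end{equation}

\medskip

{\bf Step 3: Comparison with the averaged operator.}
The space $\LL_{i-1}$ consists precisely of the $n$-local random vectors $\xi\mapsto f(\xi)\in\LL_i$, and $\mathbf X$ is the compression to $\LL_{i-1}$ of the operator $f(\xi)\mapsto X(\xi)f(\xi)$. Let $\iota:\LL_i\to\LL_{i-1}$ be the inclusion of the vectors which do not depend on $\xi$. For $f\in\LL_i$, the random vector $X(\xi)^jf$ is $j$-local. So the compression has no effect on it for $j\le n$, and
\begin{equation}\label{eq:moments}
\iota^*\mathbf X^j\iota=\E_\xi X(\xi)^j\quad\text{for $0\le j\le n$.}
\end{equation}

Put $J=\iota K^{1/2}$, so that $J^*J=K$, and
$$ T(\xi)=\theta_i-X(\xi)+K,\qquad\mathbf T=\theta_i-\mathbf X+JJ^*. $$
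Both operators have spectrum in $[\delta,4]$, the first by \eqref{eq:corrected} and the second by the assumption of the claim. In fact $\mathbf T\ge\delta+JJ^*$, and so
\begin{equation}\label{eq:BS}
J^*\mathbf T^{-1}J\le J^*(\delta+JJ^*)^{-1}J=K(\delta+K)^{-1}\le\frac1{1+\delta}\le1-\frac\delta2.
\end{equation}

Let $Y_j(\xi)=K^{1/2}X(\xi)^jK^{1/2}$. Expanding $p(T(\xi))$ and splitting each factor $K$ as $K^{1/2}K^{1/2}$, we find a non-commutative polynomial $Q$ with
$$ K^{1/2}p(T(\xi))K^{1/2}=Q(Y_0,\dots,Y_n). $$
The degree and the coefficients of $Q$ are bounded in terms of $p$. The same expansion and \eqref{eq:moments} give
$$ J^*p(\mathbf T)J=Q(\E Y_0,\dots,\E Y_n). $$
All $Y_j$ are contractions, and $Y_0=K$ is deterministic. Hence there is $\beta>0$, depending only on $p$ and $\delta$, such that these two operators differ by at most $\delta/8$ in norm whenever
\begin{equation}\label{eq:event}
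\|Y_j(\xi)-\E Y_j\|\le\beta\quad\text{for $j=1,\dots,n$.}
\end{equation}
In this case, \eqref{eq:poly} and \eqref{eq:BS} yield
$$ K^{1/2}T(\xi)^{-1}K^{1/2}\le1-\frac\delta2+\frac{3\delta}8<1. $$
This implies $K\le T(\xi)$, which is the inequality $X(\xi)\le\theta_i$.

Finally, the operators $X(\xi)^j$ with $j\le n$ are $n$-local. By \eqref{eq:trace} and Lemma \ref{lem:conc}, the event \eqref{eq:event} has positive probability for large $R$, and it fails with probability at most the bound in the claim.
\end{proof}

\section{Surfaces of large injectivity radius}\label{sec:inj}

In this section, we prove Theorem \ref{thm:variable}. We fix $m\ge2$ and $\eta\in(0,1/6)$. Let $S$ be a closed surface with Gaussian curvature in $[-1,0]$, and put
$$ R=\inj(S),\qquad\theta=e^{-\lambda_0(\widetilde S)}. $$
By Cheng's comparison theorem \cite{Ch84}, we have $e^{-1/4}\le\theta\le1$. All constants below depend only on $m$ and $\eta$, and $R$ is assumed to be large in terms of these constants.

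\subsection{Magnetic heat operators}

Since the curvature is bounded and $R\ge1$, there are an absolute constant $d_0$ and a triangulation of $S$ such that every triangle has diameter at most $1$ and every ball of radius $1$ meets at most $d_0$ triangles (see \cite{BDG18,Bow20}). By volume comparison, the number of triangles meeting a ball is bounded in terms of its radius. Let $\Gamma$ be the $1$-skeleton. Its vertex degrees are at most $d_0$, and its graph distance satisfies $\dist\le\dist_\Gamma\le d_0(\dist+1)$, where $\dist$ is the distance in $S$.

A \emph{potential} is a simplicial $1$-chain $\sigma$ with coefficients in $\Z/m\Z$, and its \emph{vortices} are the vertices in the support of $\partial\sigma$. For a path $\gamma$ which avoids the vertices and has its endpoints outside $\Gamma$, we have the intersection number $\sigma\cdot\gamma\in\Z/m\Z$. It depends only on the coefficients of the edges met by $\gamma$. We regard a $2$-chain $b$ as a function which is constant on each triangle, and choose the signs so that $(\partial b)\cdot\gamma=b(y)-b(x)$ for paths $\gamma$ from $x$ to $y$.

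Let $\zeta=e^{2\pi i/m}$. If $\sigma$ is a cycle, then $\chi_\sigma(\gamma)=\zeta^{\sigma\cdot\gamma}$ is a character. By Poincar\'e duality, $\sigma\mapsto\chi_\sigma$ is a surjective homomorphism from the group of cycles to $\mathrm{Hom}(\pi_1(S),\mu_m)$.

Let $p$ be the heat kernel of $\widetilde S$ at time $1$. By comparison with the Euclidean and the hyperbolic plane \cite{Ch84}, we have $p\le1/(4\pi)$, and there is a constant $\rho$ with
\begin{equation}\label{eq:tail}
\int_{\dist(\tilde x,\tilde y)>\rho}p(\tilde x,\tilde y)\,d\tilde y\le\eta\quad\text{for all $\tilde x\in\widetilde S$.}
\end{equation}
For a potential $\sigma$, we define a self-adjoint operator $A_\sigma$ on $L^2(S,\C^{m-1})$ by
$$ (A_\sigma f)_j(x)=\int_{\dist(\tilde x,\tilde y)\le\rho}p(\tilde x,\tilde y)\,\zeta^{j\,\sigma\cdot[x,y]}f_j(y)\,d\tilde y,\qquad1\le j<m. $$
Here $\tilde x$ is a lift of $x$, the point $y$ is the projection of $\tilde y$, and $[x,y]$ is the projection of the geodesic segment from $\tilde x$ to $\tilde y$. Let $A$ be the operator on $L^2(S)$ given by the same formula without the phase. Then $\|A\|\le1$ and $|A_\sigma f|\le A|f|$ pointwise.

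If $U$ lies in a ball of radius $R-\rho$, then $1_UA1_U$ can be lifted isometrically to $\widetilde S$, where it is dominated by the heat operator. Hence
\begin{equation}\label{eq:localbound}
\|1_UA_\sigma1_U\|\le\|1_UA1_U\|\le\theta\quad\text{for such $U$ and all $\sigma$.}
\end{equation}
Since $R>\rho$ and $p\le1$, we also have, for every measurable set $U$,
\begin{equation}\label{eq:HS}
\|A1_U\|_{\HS}^2\le\area(U),\qquad\|A_\sigma1_U\|_{\HS}^2\le m\area(U).
\end{equation}
If $\sigma$ is a cycle, then the phases are the parallel transport of a flat bundle. Without the restriction $\dist(\tilde x,\tilde y)\le\rho$, the operator $A_\sigma$ would be unitarily equivalent to the direct sum of the heat operators of $\Delta^{\chi_\sigma^j}$, $1\le j<m$. By \eqref{eq:tail} and the Schur test,
\begin{equation}\label{eq:heat}
\exp\big(-\lambda_1^{\chi_\sigma^j}(S)\big)\le\sup\mathrm{spec}(A_\sigma)+\eta\quad\text{for cycles $\sigma$ and $1\le j<m$.}
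\end{equation}

We fix $D$ with $\frac12(\pi\rho/(2D))^2\le\eta$. For a subgraph or a walk $Z$ in $\Gamma$, we denote its closed $(\rho+D)$-neighbourhood in $S$ by $Z^+$.

Given $s\in\mathbb N$, let $\NN$ be a maximal set of vertices with mutual $\Gamma$-distances at least $s$. We call its elements \emph{roots}. Joining every other vertex to one neighbour closer to $\NN$, we obtain a spanning forest $\FF$ of $\Gamma$. Each of its trees contains exactly one root, has depth less than $s$, and has at most $d_0^{s+1}$ vertices. The value of $s$ is determined in the next proposition.

\subsection{A thin network through the roots}

\begin{proposition}\label{prop:network}
There is a constant $s$ such that, for large $R$, there is a connected subgraph $Z\subset\Gamma$ which contains $\NN$ and satisfies
$$ 1_{Z^+}A1_{Z^+}\le\theta+2\eta. $$
\end{proposition}

\begin{proof}
Let $P$ be the spectral projection of $A$ for the interval $(\theta+\eta,1]$. It has finite rank, and $A\le\theta+\eta+P$. So it suffices to achieve
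\begin{equation}\label{eq:aim}
\|P1_{Z^+}P\|=\|1_{Z^+}P1_{Z^+}\|\le\eta.
\end{equation}
For every $l\ge1$ we have $P\le(\theta+\eta)^{-2l}A^{2l}$. If $U$ has diameter at most $R-(l+1)\rho$, then \eqref{eq:localbound} and \eqref{eq:HS} give
\begin{equation}\label{eq:ghost}
\|A^l1_U\|\le\theta^l,\qquad\tr(P1_UP)\le\frac{\theta^{2l-2}\area(U)}{(\theta+\eta)^{2l}}\le\frac{2\area(U)}{(1+\eta)^{2l}}.
\end{equation}
Let $C_1$ be a constant such that each point lies in $e^+$ for at most $C_1$ edges $e$. Choose $k\ge81$ with $72C_1/\sqrt k\le\eta/2$.

\medskip

{\bf Step 1: Small cuts.} We show that there is a constant $a$ such that every cut of $\Gamma$ with fewer than $k$ edges has at most $a$ vertices on one of its sides.

Every triangle contains either none or two of the cut edges. Joining the midpoints of the cut edges inside the triangles, we obtain fewer than $k$ disjoint simple closed curves, each of diameter less than $k$, which separate the two sides. As $R>k$, each curve bounds a disc inside a ball of radius $k$. Since $S$ is not a sphere, any two of these discs are nested or disjoint. So the complement of their union is connected, and all vertices in it lie on the same side. The other side is contained in fewer than $k$ balls of radius $k$.

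\medskip

{\bf Step 2: Neighbourhoods of the roots.} For a root $v$, let $Z_v$ be the subgraph induced by the $\Gamma$-ball of radius $a$ about $v$, and let $Z_0=\bigcup_vZ_v$. Choose $l$ with $(1+\eta)^{-2l}\le\eta/2$. Then choose $s>2a$ so large that the sets $Z_v^+$ have mutual distances larger than $2l\rho$. If $f$ is supported in $Z_0^+$, then the functions $A^l1_{Z_v^+}f$ have disjoint supports. For large $R$, \eqref{eq:ghost} yields $\|A^lf\|\le\theta^l\|f\|$, and therefore
\begin{equation}\label{eq:roots}
\|P1_{Z_0^+}P\|\le\eta/2.
\end{equation}
For large $R$ there are at least two roots, and every $Z_v$ has more than $a$ vertices.

\medskip

{\bf Step 3: A highly connected system of short walks.} Contract each $Z_v$ to the single vertex $v$, and double all remaining edges. We obtain an Eulerian multigraph. By Step 1, any two roots are joined in it by $2k$ edge-disjoint paths.

We use Lov\'asz's splitting-off theorem \cite{Lo76}. It states that the edges at any vertex $z$ of an Eulerian multigraph can be paired in such a way that replacing each pair $xz,zy$ by an edge $xy$ preserves the edge-connectivity between any two vertices other than $z$. Loops are discarded throughout. We apply this successively to all vertices which are not roots. The result is a $2k$-edge-connected multigraph on $\NN$. Each of its edges $vv'$ is represented by a walk in $\Gamma$ from $Z_v$ to $Z_{v'}$, and these walks together use every edge of $\Gamma$ at most twice.

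The walks may be long, so we subdivide them. At most $g=2d_0^{s+2}$ of their steps start in any given tree of $\FF$. Divide each walk into blocks of $g^2$ consecutive steps and a shorter remainder. The steps of each block start in at least $g$ different trees, and each tree occurs in this way for at most $g$ blocks. By Hall's theorem, we can assign to each block one of its trees so that no tree is assigned twice. In each block, we insert a detour within the assigned tree to its root and back, and we cut the walk at this root.

Replacing an edge of a multigraph by a walk with the same endpoints does not decrease the size of any cut. So we obtain a $2k$-edge-connected multigraph $H$ on $\NN$ whose edges are represented by walks of at most $2g^2+2s$ steps. These walks together use every edge of $\Gamma$ at most four times.

\medskip

{\bf Step 4: Selecting the walks.} For each walk $w$ representing an edge of $H$, put $M_w=P1_{w^+}P/(4C_1)$. Then $\sum_wM_w\le1$. The sets $w^+$ have bounded diameter and area, so \eqref{eq:ghost} gives $\tr M_w\le1/k$ for large $R$. Lemma \ref{lem:thin} provides a connected spanning subgraph $H'$ of $H$ with
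$$ \sum_{w\in H'}P1_{w^+}P\le\frac{72C_1}{\sqrt k}\le\frac\eta2. $$
Let $Z$ be the union of $Z_0$ and the walks in $H'$. Then $Z$ is connected, and \eqref{eq:aim} follows from the last inequality and \eqref{eq:roots}.
\end{proof}

\subsection{Potentials with vortices at the roots}

From now on, $s$, $\NN$ and $\FF$ are fixed as in Proposition \ref{prop:network}. Let $\CC$ be the group of potentials all of whose vortices are roots.

\begin{proposition}\label{prop:vortices}
There is a constant $c>0$ such that the following holds for large $R$. A uniformly random $\sigma\in\CC$ satisfies $A_\sigma\le\theta+\eta$ with positive probability, and with probability at least $1-\area(S)\exp(-e^{cR})$.
\end{proposition}

\begin{proof}
The coefficients $\omega_e$ of $\sigma\in\CC$ on the edges $e\notin\FF$ can be prescribed arbitrarily. They determine the coefficients on $\FF$, by solving $\partial\sigma=0$ at the vertices of each tree from the leaves towards the root. So the $\omega_e$ are independent and uniform. The coefficient on an edge of $\FF$ depends only on those $\omega_e$ for which $e$ has an endpoint in the same tree.

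Let $G$ be the graph whose vertices are the triangles and the edges outside $\FF$, two of them being adjacent if their distance in $S$ is at most $r_0=\rho+2s$. A triangle $F$ carries the space $L^2(F,\C^{m-1})$ and a constant variable. An edge $e$ carries the zero space and the variable $\omega_e$. The degrees of $G$ are bounded by a constant, and $G$ has $O(\area(S))$ vertices. The operator $A_\sigma$ is $1$-local. By \eqref{eq:HS}, it satisfies the standing assumptions of Theorem \ref{thm:local} for some constant $d$. Let $n$ be the constant given by that theorem for $\eps=\eta$.

A ball of radius $t$ in $G$ lies in a ball of radius $(t+1)(r_0+1)$ in $S$. So \eqref{eq:localbound} gives condition (i) with a radius which is at least a constant multiple of $R$. It remains to verify condition (ii), and this is a consequence of gauge invariance.

We may treat the components $j\in\{1,\dots,m-1\}$ separately, so we fix $j$. We view an $n$-local random vector as a function $f(\sigma,x)$ on $\CC\times S$. With $r=(n+1)(r_0+1)$, the function $f(\cdot,x)$ depends only on the coefficients of $\sigma$ on edges in the closed ball $B(x,r)$. The finite abelian group of $2$-chains acts unitarily on $L^2(\CC\times S)$ by
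$$ (U_bf)(\sigma,x)=\zeta^{j\,b(x)}f(\sigma+\partial b,x). $$
This action preserves $n$-locality. Since $A_{\sigma+\partial b}=\zeta^{-jb}A_\sigma\zeta^{jb}$ on the $j$-th component, it commutes with the operator $f(\sigma,\cdot)\mapsto A_\sigma f(\sigma,\cdot)$. Decomposing $f$ into isotypic components, we may therefore assume that $U_bf=\alpha(b)f$ for all $b$, where $\alpha$ is a character of the group of $2$-chains.

Suppose that $f(\cdot,x)\ne0$ and that $b$ has the constant value $t$ on all triangles meeting $B(x,r)$. Then $\partial b$ vanishes on the edges in $B(x,r)$, and so $\alpha(b)=\zeta^{jt}$. Now suppose that $f(\cdot,x)\ne0$ and $f(\cdot,y)\ne0$ for two points with $\dist(x,y)>2r+1$. Let $b$ be equal to $1$ on the triangles meeting $B(x,r)$ and $0$ elsewhere. Then $\alpha(b)$ equals both $\zeta^j$ and $1$, which is impossible.

Hence all functions $f(\sigma,\cdot)$ are supported in a set of diameter at most $2r+1$. For large $R$, \eqref{eq:localbound} gives $\langle A_\sigma f(\sigma,\cdot),f(\sigma,\cdot)\rangle\le\theta\|f(\sigma,\cdot)\|^2$ for every $\sigma$. This proves (ii), and the proposition follows from Theorem \ref{thm:local}.
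\end{proof}

\subsection{Removing the vortices}

\begin{proof}[Proof of Theorem \ref{thm:variable}]
We may assume $\eps<1$, and we take $\eta=\eps/6$. Let $Z$ be the subgraph from Proposition \ref{prop:network}, and fix a spanning tree of $Z$. For $\sigma\in\CC$, the $0$-chain $\partial\sigma$ is supported in $\NN\subset Z$ and its coefficients sum to zero. So there is a unique chain $\sigma'$ on this tree with $\partial\sigma'=\partial\sigma$. Put $\hat\sigma=\sigma-\sigma'$. The map $\sigma\mapsto\hat\sigma$ is a homomorphism from $\CC$ to the group of cycles, and it is the identity on cycles. Hence $\chi_{\hat\sigma}$ is uniformly distributed if $\sigma$ is. By Proposition \ref{prop:vortices}, it suffices to show that $\chi_{\hat\sigma}$ satisfies \eqref{eq:good} whenever $A_\sigma\le\theta+\eta$.

Define functions on $S$ by
$$ u(x)=\frac\pi2\min\Big\{1,\frac{(\dist(x,Z)-\rho)_+}{D}\Big\},\qquad\phi=\sin u,\qquad\psi=\cos u. $$
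The kernel of $A_{\hat\sigma}-\phi A_{\hat\sigma}\phi-\psi A_{\hat\sigma}\psi$ is the kernel of $A_{\hat\sigma}$ multiplied by $1-\cos(u(x)-u(y))$. By the choice of $D$, this factor is at most $\eta$ when $\dist(x,y)\le\rho$. So this operator has norm at most $\eta$.

A segment of length at most $\rho$ which starts at a point with $\phi\ne0$ does not meet $Z$. Therefore $\phi A_{\hat\sigma}\phi=\phi A_\sigma\phi\le(\theta+\eta)\phi^2$. The function $\psi$ is supported in $Z^+$. So the inequality $|A_{\hat\sigma}f|\le A|f|$ and Proposition \ref{prop:network} give $\psi A_{\hat\sigma}\psi\le(\theta+2\eta)\psi^2$. Altogether, $A_{\hat\sigma}\le\theta+3\eta$. By \eqref{eq:heat}, we have for $1\le j<m$,
$$ \lambda_1^{\chi_{\hat\sigma}^j}(S)\ge-\log(\theta+4\eta)\ge\lambda_0(\widetilde S)-4e^{1/4}\eta\ge\lambda_0(\widetilde S)-\eps. $$
This finishes the proof.
\end{proof}

\section{Capping off short geodesics and cusps}\label{sec:capping}

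In this section, $S$ is a hyperbolic surface of finite area. We use tangle-freeness only through the following lemma, which is a version of an observation in \cite{MT22}.

\begin{lemma}\label{lem:cyclic}
If $S$ is $6L$-tangle-free, then, for every $x\in S$, the loops at $x$ of length at most $L$ generate a trivial or cyclic subgroup of $\pi_1(S,x)$.
\end{lemma}

\begin{proof}
Suppose that this fails at $x$. Let $\alpha$ be a shortest non-contractible loop at $x$, and let $\beta$ be a shortest loop at $x$ whose class is not in $\langle\alpha\rangle$. Both are geodesic loops of length at most $L$.

Each of them consists of two minimizing segments from $x$ to its midpoint, since it would otherwise be a product of two shorter loops. The two midpoints are distinct. Otherwise a half of $\alpha$ and a half of $\beta$ would form a non-contractible loop which has the same length as $\alpha$ and can be shortened at its corner. It follows that $\alpha$ and $\beta$ are simple and meet only at $x$.

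A regular neighbourhood of $\alpha\cup\beta$ is thus a pair of pants or a one-holed torus. Since $\alpha$ is simple, $\langle\alpha\rangle$ is a maximal abelian subgroup, and so $\alpha$ and $\beta$ do not commute. Hence no boundary curve of the neighbourhood is contractible. In the case of the torus, we also cut along $\alpha$. Passing to geodesic representatives or cusps, we obtain a pair of pants of total boundary length at most $6L$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T\ge2\pi$ be large in terms of $m$ and $\eps$, and let $S$ be $6T^3$-tangle-free.

\medskip

{\bf Step 1: Wide collars.} Write $S=\mathbb H^2/\Lambda$. Consider a maximal cyclic subgroup $\langle\gamma\rangle\subset\Lambda$ whose generator is parabolic or has translation length $l\le T$. In the parabolic case, we put $l=0$. For $z\in\mathbb H^2$, let $w(z)$ be the length of the arc from $z$ to $\gamma z$ along a horocycle, or along a curve equidistant from the axis of $\gamma$.

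The points of $\{w\le T^3\}$ are moved by $\gamma$ a distance at most $T^3$. By Lemma \ref{lem:cyclic}, these sets are disjoint for different subgroups. They project to disjoint embedded neighbourhoods of all cusps and of all primitive closed geodesics of length at most $T$. We call these neighbourhoods \emph{collars}. In a cusp, and on each side of a geodesic, the metric is
$$ \frac{dw^2}{w^2-l^2}+w^2dt^2,\qquad t\in\R/\Z. $$
In particular $|\nabla\log w|\le1$, and the zone $2T^2\le w\le T^3$ has width at least $\log(T/2)$.

\medskip

{\bf Step 2: Capping.} We remove the part $\{w<2T^2\}$ of every collar. To each resulting boundary circle we attach a disc with the metric
$$ \frac{dw^2}{w^2+E(w)}+w^2dt^2,\qquad0\le w\le2T^2. $$
Here $E$ is smooth, equals $4\pi^2$ on $[0,T^2]$, equals $-l^2$ near $2T^2$, and satisfies $-4\le E'\le0$. Such a function exists because $4\pi^2+l^2\le2T^2$. Near $w=0$, this is the metric of a hyperbolic disc. Its Gaussian curvature is $-1-E'(w)/(2w)$.

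We obtain a closed, possibly disconnected surface $S'$ with curvature in $[-1,-1+2/T^2]$. By McKean's inequality \cite{Ch84}, the universal covers of its components have $\lambda_0\ge\frac14-\frac1{2T^2}$.

A closed geodesic of $S'$ which avoids the attached discs is a closed geodesic of $S$ of length larger than $T$. A closed geodesic which meets an attached disc is not contractible, so it leaves the larger disc $\{w\le T^3\}$ and has length at least $\log(T/2)$. For large $T$, Theorem \ref{thm:variable} therefore applies to each component of $S'$, with $\eps/2$ in place of $\eps$. It gives a flat $\mu_m$-bundle over $S'$ whose non-trivial powers have no spectrum below
$$ \lambda=\frac14-\frac1{2T^2}-\frac\eps2. $$

\medskip

{\bf Step 3: Returning to $S$.} We trivialize this bundle over the discs $\{w\le T^3\}$ of $S'$ and extend it trivially over the collars of $S$. This defines a character $\chi:\pi_1(S)\to\mu_m$.

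Let $u:S\to[0,\pi/2]$ be equal to $0$ on the sets $\{w\le2T^2\}$, equal to $\pi/2$ outside the collars, and an affine function of $\log w$ in between. Then $|\nabla u|\le\pi/(2\log(T/2))$. For a compactly supported section $f$ of the line bundle of $\chi^j$, $1\le j<m$, we have
$$ \int_S|\nabla f|^2=\int_S|\nabla(f\sin u)|^2+\int_S|\nabla(f\cos u)|^2-\int_S|\nabla u|^2|f|^2. $$
The section $f\sin u$ can be regarded as a section over $S'$, so its Rayleigh quotient is at least $\lambda$. The section $f\cos u$ is an ordinary function supported in the collars. Its Rayleigh quotient is at least $1/4$, which is the bottom of the spectrum of every quotient $\mathbb H^2/\langle\gamma\rangle$. Hence
$$ \lambda_1^{\chi^j}(S)\ge\lambda-\frac{\pi^2}{4\log^2(T/2)}\ge\frac14-\eps $$
for large $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) The lower bounds follow from Theorem \ref{thm:variable}. Every flat bundle is trivial over an embedded ball. So $\nu(S_n)$ is at most the first Dirichlet eigenvalue of a hyperbolic disc of radius $\inj(S_n)$, which tends to $1/4$.

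(b) The proof of Theorem \ref{thm:main} uses only the conclusion of Lemma \ref{lem:cyclic}, and this conclusion passes to covers. So the construction can be repeated indefinitely with the same constants.
\end{proof}

\section{Some open problems}\label{sec:problems}

We close with three questions which our methods leave open.

\begin{problem}[Rate Problem]
Let $\eps(R)$ be the supremum of $1/4-\nu^2(S)$ over all closed hyperbolic surfaces with $\inj(S)\ge R$. We have shown that $\eps(R)>0$ for all $R$ and that $\eps(R)\to0$. The rate given by our proof is very poor. Does $\eps(R)$ decay exponentially?
\end{problem}

\begin{problem}[Locality Problem]
Let $\lambda_R(S)$ be the infimum of the first Dirichlet eigenvalues of all metric balls of radius $R$ in $S$, whatever their topology. Is there, for every $\eps>0$, a radius $R$ such that $\nu^2(S)\ge\min\{\lambda_R(S),1/4\}-\eps$ for all closed hyperbolic surfaces? The difficulty is that short separating curves may obstruct the network of Proposition \ref{prop:network}.
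\end{problem}

\begin{problem}[Exact Gap Problem]
Hatcher and Petri \cite{HP26} ask whether $\nu^2(S)$ is always at least the minimum of $1/4$ and the spectral gap of $S$. Theorem \ref{thm:main} confirms this for $L$-tangle-free surfaces whose spectral gap is at most $1/4-\eps$, where $L=L(\eps)$. Is it true for tangle-free surfaces with a larger spectral gap? Theorem \ref{thm:counter} shows that the bound $1/4$ would then have to come from the spectral gap, and not from the injectivity radius alone.
\end{problem}

\end{document}
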